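\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Mm}{\mathbb{M}}
\newcommand{\epsi}{\varepsilon}
\newcommand{\de}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\odd}{odd}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cw}{cw}
\DeclareMathOperator{\ins}{in}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}[section]

\title[Gibbs measures of topological dimer models]{Uniqueness of the Gibbs measure for dimer models with a non-zero Chern number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider dimers on periodic planar graphs whose Kasteleyn operator has a spectral gap. Its Chern number is $0$ or $\pm1$, and four partition functions tell which case occurs. When it is non-zero, we prove that the model forgets arbitrary boundary conditions exponentially fast and has exactly one Gibbs measure. In particular, this determines all Gibbs measures for dimers on the triangular lattice.
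\end{abstract}

\maketitle

\section{Introduction}

Dimers on a bipartite planar lattice remember the boundary. Their local statistics depend on the shape of the domain \cite{CKP}, and there is a two-parameter family of ergodic Gibbs measures \cite{Sh,KOS}. This theory is built on the height function, which \textit{non-bipartite} graphs do not have. For the basic example, the triangular lattice, the limit of torus measures is well understood \cite{MS,FMS}. This does not say whether other boundary conditions produce other states.

We show that they do not, on any periodic planar graph whose Kasteleyn operator is topologically non-trivial. We borrow from Drouot \cite{Dr} the strategy of deforming a gapped operator towards a Dirac point, where a two-band model takes over.

\subsection{Bulk index}\label{sec:1.1}
Let $G$ be a connected, locally finite graph without loops, properly embedded in $\R^2$ and invariant under $\Z^2$. Let $V$ be its vertex set and $\nu>0$ a periodic weight on its edges. We assume throughout that every edge belongs to a periodic perfect matching. After enlarging the cell, these matchings can be taken $\Z^2$-periodic. The cell then has an even number $2N$ of vertices, and $G$ has a periodic \textit{Kasteleyn orientation}: every face has an odd number of clockwise edges -- see \cite[\S2]{KSW}. The Kasteleyn operator is
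\[
(Kf)(a) \de \sum_{e: a \to b} \nu(e) f(b) - \sum_{e : b \to a} \nu(e) f(b).
\]
It is real and antisymmetric, so $H \de -iK$ is selfadjoint. Let $K(\xi)$ and $H(\xi)$ be their restrictions to functions with $\psi(a+n) = e^{i\xi\cdot n}\psi(a)$, $n \in \Z^2$. We call $\nu$ \textit{gapped} if
\begin{equation}\label{eq:gap}
\forall \xi \in \R^2, \qquad \det K(\xi) \neq 0.
\end{equation}
This is the usual off-criticality condition. The negative eigenspaces of $H(\xi)$ then form a bundle over $\R^2/2\pi\Z^2$. We denote its Chern number by $c_1(\nu)$.

The weight of a matching $M$ is $\nu(M) = \prod_{e \in M} \nu(e)$. Let $Z$ be the total weight of the perfect matchings of $G/\Z^2$. They fall into four \textit{sectors}: two matchings are in the same sector if their symmetric difference vanishes in $H_1(\R^2/\Z^2,\Z/2)$. A sector is \textit{dominant} if it weighs more than $Z/2$.

\begin{thm}\label{thm:1}
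Let $\nu$ be gapped. If a sector is dominant then $c_1(\nu) = 0$. Otherwise $|c_1(\nu)| = 1$.
\end{thm}

Nash and O'Connor \cite{NO} introduced this invariant for dimers and computed it on examples. For ferromagnetic Ising models, the threshold $Z/2$ is the critical point found in \cite{CD}. For a family of triangular lattices it appears in \cite{S+}.

\subsection{Boundary conditions and Gibbs measures}
We call a finite set $\Omega \subset V$ \textit{admissible} if both $\Omega$ and $V \setminus \Omega$ have perfect matchings. No regularity is required. Let $K_\Omega$ be the restriction of the matrix $K$ to $\Omega \times \Omega$. Let $\mu_\Omega$ be the probability measure proportional to $\nu(M)$ on perfect matchings of $\Omega$.

A \textit{Gibbs measure} is a probability measure on perfect matchings of $G$ with the following property. For every finite $D \subset V$, given the dimers that are not contained in $D$, the set $\Omega \subset D$ of remaining vertices is matched according to $\mu_\Omega$. Translation invariance is not assumed. Our main result is:

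\begin{thm}\label{thm:2}
Let $\nu$ be gapped with $c_1(\nu) \neq 0$. There exist $C, \gamma > 0$ such that if $R \geq C$ and $\Omega$ is admissible,
\begin{equation}\label{eq:main}
B(b,R) \subset \Omega, \ \ a \in B(b,\gamma R) \quad \Rightarrow \quad \big|K_\Omega^{-1}(a,b) - K^{-1}(a,b)\big| \leq Ce^{-\gamma R}.
\end{equation}
Here $K^{-1}$ is the inverse of $K$ on $\ell^2(V)$. The model has exactly one Gibbs measure $\mu$. If $e_1, \dots, e_k$ are disjoint edges and $A$ is the set of their endpoints, then
\begin{equation}\label{eq:local}
\mu(e_1, \dots, e_k \in M) = \nu(e_1) \cdots \nu(e_k) \cdot \big|\Pf \big(K^{-1}(a,b)\big)_{a,b \in A}\big|.
\end{equation}
\end{thm}

By Theorem \ref{thm:1}, the assumption can be tested on one cell. For instance:

\begin{cor}\label{cor:1}
The conclusions of Theorem \ref{thm:2} hold on the triangular lattice, with arbitrary positive weights $w_1,w_2,w_3$ in the three lattice directions. For each period, they persist under small perturbations of the weights with that period.
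\end{cor}

The gap alone is not enough. A bipartite model in a gaseous phase can satisfy \eqref{eq:gap}, and it still has infinitely many Gibbs measures \cite{KOS}. The difficulty is that $K_\Omega^{-1}$ may be exponentially large in the size of $\Omega$, which defeats the exponential decay of $K^{-1}$. We prove that a non-zero Chern number forbids such growth in the bulk.

The lack of a non-bipartite counterpart to \cite{KOS} is emphasized in \cite{KSW,Bo,S+}. The closest work that we know of is by Xu \cite{Xu}, on the spectral gap of the quantum dimer model on the triangular lattice. It deals with blocks and bands of that lattice, and identifies the chiral edge mode of $K_\Omega$ as the obstacle to estimates in finite domains. Theorem \ref{thm:2} covers:
\begin{itemize}
\item \textit{Every} periodic planar graph with a gapped weight of non-zero Chern number, with no small parameter and no explicit solution;
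\item \textit{Every} boundary condition, hence all Gibbs measures, periodic or not.
\end{itemize}
To our knowledge, uniqueness is new already for the uniform triangular lattice. We do not treat gapless weights, nor non-bipartite models with $c_1(\nu) = 0$.

\subsection{Sketches of proofs}
The proof of Theorem \ref{thm:1} has three parts:
\begin{itemize}
\item By the St\v{r}eda formula, $c_1(\nu) \neq 0$ forces a strict form of Tutte's matching inequality.
\item A real solution of $Kf=0$ carries a conserved current. The Tutte inequality implies that its stream function cannot attain a maximum.
\item Hence a gap can only close at a single Dirac point. As in \cite{Dr}, the Berry curvature concentrates there and contributes $\pm 1/2$, according to the sign of a mass.
\end{itemize}
The stream function is modeled on the primitive of the squared Ising fermion \cite{CS} and on the flows of \cite{KS}. The maximum principle uses a count of corners, in the spirit of \cite{GGT}.

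For Theorem \ref{thm:2} we argue by contradiction:
\begin{itemize}
\item If $K_\Omega^{-1}$ grows exponentially, a blow-up produces a solution of $Kg=0$ on $G$ whose stream function $-u$ is negative.
\item A sliding argument replaces $g$ by a periodic function times an exponential.
\item The powers $u^T$, $T>0$, define a path of weights along which the gap stays open. It tends to a Dirac point as $T \to 0$, which lets us remove the zeros of $g$. Then a single matching dominates as $T \to \infty$, and this gives $c_1(\nu) = 0$.
\end{itemize}

\subsection*{Notations}
\begin{itemize}
\item Each vertex $a$ and face $F$ has a label $x(a), x(F) \in \Z^2$, with $x(\cdot + n) = x(\cdot)+n$. We set $B(b,R) = \{a : |x(a)-x(b)| \leq R\}$.
\item For $z \in (\C^*)^2$, $P(z)$ is the determinant of $K$ on functions with $\psi(a+n) = z^n\psi(a)$. We call $z$ the multiplier of $\psi$. Thus $P(e^{i\xi}) = \det K(\xi)$.
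\item The momenta $\alpha \in \{0,\pi\}^2$ are called \textit{real}.
\item If $W$ is a finite set of vertices of a graph, $\odd(W)$ counts the finite components of odd size that remain when $W$ is deleted.
\end{itemize}

\section{Proof of Theorem \ref{thm:1}}

\subsection{Pfaffians and the parity of the index}\label{sec:2.1}
Let $\Phi$ be a bounded face of a connected subgraph of a plane graph with a Kasteleyn orientation. Walk around $\Phi$, keeping it on the left. Let $\cw(\Phi)$ count the steps made against the orientation, and let $\ins(\Phi)$ count the vertices of the ambient graph inside $\Phi$. Summing over the ambient faces in $\Phi$ and using Euler's formula gives Kasteleyn's rule \cite{Ka}:
\begin{equation}\label{eq:parity}
\cw(\Phi) + \ins(\Phi) \ \text{ is odd.}
\end{equation}
We also use the Pfaffian formula on the torus \cite{CR,KSW}. The sectors can be labeled by the real momenta so that their weights $Z_\alpha$ satisfy
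\begin{equation}\label{eq:pf}
\Pf K(\alpha) = \pm p_\alpha, \qquad p_\alpha \de Z - 2Z_\alpha,
\end{equation}
with signs independent of $\nu$. If one $p_\alpha$ is negative then the other three are positive.

Conjugation by $e^{i\xi\cdot x}$ turns $H(\xi)$ into a periodic Hermitian matrix of size $2N$, with $H(-\xi) = -\overline{H(\xi)}$. When $\nu$ is gapped, it has $N$ negative eigenvalues for every $\xi$.

The Chern number is constant along gapped paths. It does not change when $\Z^2$ is replaced by a sublattice, since this pushes the bundle forward under a covering of tori. It vanishes for a weight supported on one perfect matching, because each dimer contributes a trivial line bundle.

The next fact is known for superconductors -- see \cite{GSTD}. We include a short proof.

\begin{lem}\label{lem:parity}
If $\nu$ is gapped and no sector is dominant, then $c_1(\nu)$ is odd.
\end{lem}

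\begin{proof}
Let $L$ be the determinant of the negative bundle. Given a unit vector $s \in L(\xi)$, there is a unique unit vector $s' \in L(-\xi)$ with $s \wedge \overline{s'} = i^N e_1 \wedge \dots \wedge e_{2N}$. The map $s \mapsto s'$ extends to a linear involution of $L$ over $\xi \mapsto -\xi$.

Over a real momentum this involution is a sign. That sign is a locally constant function of the invertible antisymmetric matrix $K(\alpha)$, and it flips under conjugation by a reflection. So it equals $\sgn \Pf K(\alpha)$, up to a factor depending only on $N$.

A generic invariant section of $L$ has a simple zero at each real momentum with sign $-1$, and its other zeros come in pairs. Thus $(-1)^{c_1(\nu)} = \prod_\alpha \sgn \Pf K(\alpha)$. Comparing with a weight supported on one matching, we get $(-1)^{c_1(\nu)} = -\prod_\alpha \sgn p_\alpha$. The lemma follows.
\end{proof}

\subsection{A strict Tutte inequality}

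\begin{lem}\label{lem:tutte}
If $G$ carries a gapped weight with non-zero Chern number, there is $c > 0$ such that
\begin{equation}\label{eq:T}
W \subset V \text{ finite} \quad \Rightarrow \quad \odd(W) \leq (1-c)|W|.
\end{equation}
\end{lem}

\begin{proof}
1. Let $\omega$ be the average of the indicator functions of the $\Z^2$-periodic perfect matchings. Then $\omega \geq \omega_0 > 0$ on edges, and $\omega$ sums to $1$ at each vertex. It sums to at least $1$ on the edge boundary $\partial U$ of any finite set $U$ of odd size.

Call a finite odd component $U$ of $G - W$ \textit{small} if $|\partial U| \leq 2/\omega_0$. Small components have uniformly bounded diameter. The other finite odd components satisfy $\omega(\partial U) - 1 \geq \omega(\partial U)/2$. Therefore at most $2(|W| - \odd(W))/\omega_0$ edges at $W$ fail to end in a small component.

Assume that \eqref{eq:T} fails for every $c$. We obtain non-empty sets $W_j$ with $(1-o(1))|W_j|$ small components. The union $Y_j$ of $W_j$ and of these components satisfies $|\partial Y_j| = o(|Y_j|)$.

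2. Add a constant magnetic field: $H_\beta(a,b) \de e^{i\beta\, x(a) \wedge x(b)/2} H(a,b)$. There is $\gamma_0 > 0$ such that $H_\beta$ has no spectrum in $[-2\gamma_0,2\gamma_0]$ for small $\beta$ \cite{Be}. The St\v{r}eda formula \cite[Chapter 5]{PS} states that the trace per cell of its negative spectral projector is $N \pm c_1(\nu)\beta/2\pi$, with a universal sign. We choose the sign of $\beta$ so that this is less than $N$.

Let $\chi$ be continuous. Polynomial approximation and $|\partial Y_j| = o(|Y_j|)$ show that $|Y_j|^{-1}\operatorname{Tr}\chi(H_\beta|_{Y_j})$ converges to the trace per vertex of $\chi(H_\beta)$. Hence the proportion of eigenvalues of $H_\beta|_{Y_j}$ below $\gamma_0$ has a limit smaller than $1/2$.

3. Let $U$ be a small component. After a change of gauge, $H_\beta|_U = H|_U + O(\beta)$. The matrix $H|_U$ has odd size and symmetric spectrum. For small $\beta$, it follows that $H_\beta|_U$ has at least $(|U|+1)/2$ eigenvalues below $\gamma_0$. No edge joins two components. By the min-max principle, $H_\beta|_{Y_j}$ has at least
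\[
\sum_U \frac{|U|+1}{2} = \Big(\frac12 - o(1)\Big)|Y_j|
\]
eigenvalues below $\gamma_0$. This contradicts Step 2.
\end{proof}

Note that \eqref{eq:T} is a property of the graph. It remains available when the weight varies.

\subsection{A maximum principle}
Let $f$ be a real function with $f \cdot Kf = 0$. Its \textit{current} along an edge $e : a \to b$ is $\nu(e) f(a) f(b)$. The current is divergence free. So there is a \textit{stream function} $h$ on faces, unique up to a constant, such that
\[
h(\text{left of } e) - h(\text{right of } e) = \nu(e) f(a) f(b).
\]
It takes a single value on the faces around a zero of $f$.

\begin{lem}\label{lem:count}
Let $S$ be a connected plane graph, finite or equal to $G$, with a Kasteleyn orientation and positive weights. Let $f \neq 0$ be real with $f \cdot Kf = 0$. Assume that $h$ attains its maximum, and call \emph{top} the faces where it does. Assume that top faces are bounded and that $Kf = 0$ at their vertices.

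Let $\Gamma$ consist of the edges that border a top face and have an endpoint where $f \neq 0$. Then $\Gamma$ contains a zero of $f$. Moreover, let $\Gamma' \subset \Gamma$ be finite and connected, with a non-empty set $W$ of zeros of $f$. If $\delta$ vertices of $\Gamma'$ have a smaller degree in $\Gamma'$ than in $\Gamma$, then in $S$,
\begin{equation}\label{eq:count}
\odd(W) \geq |W| + 1 - C\delta.
\end{equation}
The constant $C$ depends only on the maximal degree of $S$.
\end{lem}

\begin{proof}
1. Reversing all edges at a vertex preserves the Kasteleyn property. Doing so wherever $f<0$, we may assume that $f \geq 0$. An edge of $\Gamma$ between two positive vertices then has a top face on its left, and a face that is not top on its right.

Every top face has a clockwise edge, so it contains a zero of $f$. From this zero, follow a path towards the support of $f$ and stop just before entering it. All faces around the vertices visited are top. Hence the last one belongs to $\Gamma$.

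2. A \textit{corner} of $\Gamma$ is an angle between two consecutive edges of $\Gamma$ at a vertex. Around a zero in $\Gamma$, all faces of $S$ are top. At a positive vertex, every edge that borders a top face is in $\Gamma$. So a corner there is either a single corner of a top face, or it meets no top face. We call a corner \textit{high} if it only meets top faces, and \textit{low} if it meets none.

Call the $\delta$ vertices in the statement \textit{defective}. At most $C\delta$ faces of $\Gamma'$ contain one. Along any other face, consecutive corners have the same type, so the face itself is high or low. Low faces have no vertex in $W$.

3. Call a corner at $w \in W$ a \textit{switch} if one of its edges enters $w$ and the other leaves $w$. If $w$ is not defective, $Kf(w) = 0$ shows that $\Gamma'$ has edges of both kinds at $w$. So $w$ has at least two switches.

Let $\Phi$ be a bounded high face. Steps between positive vertices follow the orientation. Thus $\cw(\Phi)$ has the parity of the number of corners of $\Phi$ at $W$ that are not switches. By \eqref{eq:parity}, there is such a corner whenever $\ins(\Phi)$ is even.

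Let $F_0$ and $F_1$ count the bounded high faces with $\ins(\Phi)$ even and odd, respectively. Let $E$ count the edges of $\Gamma'$ at $W$. No edge of $\Gamma$ joins two zeros, so $E$ also counts the corners at $W$. We obtain
\begin{equation}\label{eq:corners}
E \geq 2(|W| - \delta) + F_0.
\end{equation}

4. Let $Y$ be a component of $\Gamma' - W$. Consider its number of vertices, minus its number of edges, plus the number of bounded low faces of $\Gamma'$ with boundary in $Y$. This is at most $1$, with equality only if all bounded faces of $Y$ are low faces of $\Gamma'$. Call $Y$ an \textit{island} if equality holds and $Y$ has no defective vertex. If there are $I$ islands, Euler's formula for $\Gamma'$ gives
\[
1 \leq |W| - E + F_0 + F_1 + I + C\delta.
\]
With \eqref{eq:corners}, this yields $F_1 + I \geq |W| + 1 - C\delta$. It remains to attach disjoint odd sets, with all their outside neighbors in $W$, to these $F_1+I$ objects.

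5. To a face counted by $F_1$ we attach its interior vertices. By Step 2, no edge of $S$ enters this face at a positive vertex. So their outside neighbors lie in $W$.

To an island $Y$ we attach the set $U$ of vertices that lie on $Y$ or in its bounded faces. The two edges of a low corner at a vertex of $Y$ belong to $Y$. Hence, if the outer face of $Y$ contained a low corner of $\Gamma'$ at a vertex of $Y$, its whole boundary walk would consist of such corners. This is impossible, because some edge joins $Y$ to $W$. So all these low corners lie in bounded faces of $Y$, and the outside neighbors of $U$ are in $W$.

It also follows that each edge of $Y$ borders exactly one bounded face of $Y$, for which it is clockwise. Summing \eqref{eq:parity} over these faces and using Euler's formula for $Y$, we find that $|U|$ is odd. This proves \eqref{eq:count}.
\end{proof}

\begin{lem}\label{lem:max}
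Assume \eqref{eq:T}. For any positive weight, the stream function of a non-zero real solution of $Kf=0$ on $G$ does not attain its supremum.
\end{lem}

\begin{proof}
Otherwise, apply Lemma \ref{lem:count} to the balls $\Gamma_r$ around a zero of $f$, for the graph distance of $\Gamma$. Since every top face contains a zero, every vertex of $\Gamma$ is within a bounded distance $r_0$ of a zero, in $\Gamma$. As $|\Gamma_r| = O(r^2)$, we have $|\Gamma_r \setminus \Gamma_{r-r_0}| = o(|\Gamma_r|)$ along a sequence of radii. Along it, $\delta = o(|W|)$. Then \eqref{eq:count} contradicts \eqref{eq:T}.
\end{proof}

\subsection{Dirac points}
For a solution $\psi$ of $K\psi=0$ with multiplier $e^{i\xi}$, set
\[
J(\psi) \de \sum_{e : a \to b \text{ in } G/\Z^2} \nu(e) \re\big(\overline{\psi(a)}\psi(b)\big) \big(x(b) - x(a)\big) \in \R^2.
\]
The restriction of the quadratic form of $\eta \cdot \nabla_\xi H(\xi)$ to $\ker H(\xi)$ is $2\eta \cdot J$. If $\psi$ is real, its stream function is a periodic function plus a linear one, whose slope is $J(\psi)$ rotated by a right angle.

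The next lemma describes how a gap can close. The degeneracy has the shape predicted in \cite[\S1.2]{KSW}. Step 3 is a standard argument on pairs of quadratic forms, compare \cite{Ca}.

\begin{lem}\label{lem:dirac}
Assume \eqref{eq:T}. Let $\nu>0$ be a limit of gapped weights that is not gapped. Then $H(\xi)$ is singular at a single momentum $\alpha$, which is real. The real kernel of $K(\alpha)$ has dimension $2$, and $J$ maps it onto $\R^2$. The Hessian of $\xi \mapsto P(e^{i\xi})$ at $\alpha$ is non-degenerate.
\end{lem}

\begin{proof}
1. Let $f,f'$ be real kernel elements at two distinct real momenta, not both zero. Then
\begin{equation}\label{eq:J}
J(f) + J(f') \neq 0.
\end{equation}
Otherwise the current of $f+f'$ is $2\Z^2$-periodic with mean zero. Its stream function is then periodic, against Lemma \ref{lem:max}.

Now let $\psi \neq 0$ be a kernel element at a momentum $\xi$ that is not real. We claim that $J(\psi) \neq 0$. The currents $\frac12\nu(e)\re(\overline{\psi(a)}\psi(b))$ and $\frac12\nu(e)\psi(a)\psi(b)$ are divergence free. Let $A$ and $B$ be their stream functions. If $J(\psi)=0$ then $A$ is periodic. The constants $B(\cdot+n) - e^{2i\xi\cdot n}B$ form a cocycle for a non-trivial character of $\Z^2$, so they all vanish after adding a constant to $B$. Then $|B|$ is periodic.

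The non-zero solution $\re(e^{i\theta}\psi)$ has stream function $A + \re(e^{2i\theta}B)$. For a suitable $\theta$ it attains the value $\max(A+|B|)$, against Lemma \ref{lem:max}. This proves the claim.

2. Since $\nu$ is a limit of gapped weights, $H(\xi)$ has $N$ negative eigenvalues whenever it is invertible. Let $H(\alpha)$ be singular. If $\eta \cdot J$ were definite on its kernel, the matrices $H(\alpha \pm t\eta)$ would be invertible for small $t>0$, with different numbers of negative eigenvalues. So no $\eta \cdot J$ is definite.

By the Toeplitz--Hausdorff theorem, $J$ maps the unit sphere of the kernel to a convex set. Hence $J(\psi)=0$ for some unit vector $\psi$. By Step 1, $\alpha$ is real.

3. Write $\psi = f+if'$. Then $J(f) = -J(f')$, and this vector is non-zero by \eqref{eq:J}. The curve $\theta \mapsto J(f\cos\theta + f'\sin\theta)$ is an ellipse. It avoids $0$ and passes through two opposite points, so it is non-degenerate and winds around $0$.

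By \eqref{eq:J}, $J$ does not vanish on the real kernel minus the origin. So that set is not simply connected, and the kernel has dimension $2$. By homogeneity $J$ is onto, and \eqref{eq:J} then excludes a second singular momentum.

Finally, $\eta \cdot J$ has negative determinant for all $\eta \neq 0$. By Schur's formula, $P(e^{i(\alpha+\eta)})$ is a non-zero multiple of this determinant, up to $O(|\eta|^3)$. The Hessian is therefore definite.
\end{proof}

\begin{lem}\label{lem:dominant}
If $\nu$ is gapped and a sector is dominant, then $c_1(\nu)=0$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:tutte} we may assume \eqref{eq:T}. Let $p_\alpha(\nu)<0$ and set $t_e = \nu(e)/(1+\nu(e))$. The function
\[
\frac{p_\alpha}{\prod_e (1+\nu(e))} = \sum_M \pm \prod_{e \in M} t_e \prod_{e \notin M}(1-t_e)
\]
is affine in each $t_e \in [0,1]$. Move the coordinates one at a time to $0$ or $1$, without increasing it. The final point is the indicator function of a perfect matching $M$, since the function vanishes at the other corners of the cube.

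Contract this path slightly towards its starting point. We get a path of positive weights on which $p_\alpha<0$, so that the other three Pfaffians do not vanish either. By Lemma \ref{lem:dirac} the gap never closes. At the end, the weights are large on $M$ and small elsewhere. Removing the small ones keeps the gap open, hence $c_1(\nu)=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}
It remains to treat a gapped weight with no dominant sector. By Lemma \ref{lem:parity}, its Chern number $k$ is non-zero, so \eqref{eq:T} holds. Deform the weight towards one that is concentrated on a single matching. The gap closes for the first time at some $\nu_0>0$. Let $\alpha$ be the momentum given by Lemma \ref{lem:dirac}.

Just before $\nu_0$, the Chern number is $k$, and $p_\alpha>0$ by Lemma \ref{lem:dominant}. The polynomial $p_\alpha$ is affine in each variable, hence harmonic, and it vanishes at $\nu_0$. So it also takes negative values arbitrarily close to $\nu_0$. We now compare the two sides, following \cite[\S2]{Dr}.

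For $(\eta,\nu)$ near $(0,\nu_0)$, let $\Pi$ be the spectral projector of $H(\alpha+\eta)$ for its two eigenvalues near $0$. Let $E_0$ be a real isometry from $\C^2$ onto the kernel at $(0,\nu_0)$, and $E = \Pi E_0(E_0^*\Pi E_0)^{-1/2}$. In terms of the Pauli matrices, the two-band model is
\[
\Mm(\eta) \de E^* H(\alpha+\eta) E = d_0 + d_1\sigma_1 + d_2\sigma_3 + d_3\sigma_2.
\]
As $\Mm(-\eta) = -\overline{\Mm(\eta)}$, the functions $d_0,d_1,d_2$ are odd in $\eta$, while $d_3$ is even:
\[
(d_1,d_2) = L_\nu\eta + O(|\eta|^3), \qquad d_3 = m(\nu) + O(|\eta|^2).
\]
The range of $\Pi$ at $\eta=0$ is a real subspace. Splitting the Pfaffian accordingly shows that $p_\alpha$ equals the mass $m$ times a continuous non-vanishing function.

By Lemma \ref{lem:dirac}, $d_1^2+d_2^2-d_0^2 \geq c|\eta|^2$ near $(0,\nu_0)$. Hence $L_\nu$ is invertible, and all weights near $\nu_0$ with $m \neq 0$ are gapped. For these, with $d=(d_1,d_2,d_3)$ and $\epsi$ small,
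\[
c_1(\nu) = I_\epsi(\nu) \pm \frac{1}{4\pi}\int_{|\eta|<\epsi} \frac{d \cdot (\partial_1 d \times \partial_2 d)}{|d|^3}\, d\eta.
\]
The sign is fixed. The term $I_\epsi$ collects the Berry curvature outside the disk, that of the $N-1$ lowest bands inside it, and a boundary integral due to $E^*\nabla_\eta E$. It is continuous at $\nu_0$.

The numerator above is $m \det L_\nu + O(|\eta|^2)$, and $|d| \geq c(|m|+|\eta|)$. So the remainder contributes $O(\epsi)$. We rescale $\eta$ by $|m|$ in the main term and use dominated convergence. As $\nu \to \nu_0$,
\[
c_1(\nu) = I_\epsi(\nu_0) \pm \tfrac12 \sgn\big(m(\nu) \det L_{\nu_0}\big) + O(\epsi) + o(1).
\]
Thus the Chern numbers on the two sides differ by exactly $1$. On the side $p_\alpha<0$ the Chern number vanishes, by Lemma \ref{lem:dominant}. Therefore $|k|=1$. \qed

\section{Proof of Theorem \ref{thm:2}}

From now on $\nu$ is gapped and $c_1(\nu) \neq 0$. In particular \eqref{eq:T} holds.

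\subsection{Estimates in finite domains}\label{sec:3.1}
Let $Z(D)$ be the total weight of the perfect matchings of a finite set $D \subset V$. Let $\Omega$ be admissible and $S$ a component of the graph that it induces. The complement of $S$ has a perfect matching. So each bounded face of $S$ contains an even number of vertices, and by \eqref{eq:parity} the orientation of $S$ is Kasteleyn.

Kasteleyn's theorem \cite{Ka} then says that all matchings of $\Omega$ have the same sign in $\Pf K_\Omega$. It follows, as in \cite{Ke}, that \eqref{eq:local} holds for $\mu_\Omega$ with $K_\Omega^{-1}$ in place of $K^{-1}$. It also follows that
\begin{equation}\label{eq:monomer}
|K_\Omega^{-1}(a,b)| \leq Z(\Omega \setminus \{a,b\})/Z(\Omega).
\end{equation}

The function $f = K_\Omega^{-1}(\cdot,b)$ vanishes at $b$ by antisymmetry. After extension by zero, it satisfies $f \cdot Kf=0$ on $G$. So it has a stream function.

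\begin{lem}\label{lem:finite}
This stream function attains its maximum on the faces around $b$.
\end{lem}

\begin{proof}
The function $f$ is supported in the component $S$ of $b$. Since $|S|$ is even, Euler's formula shows that the outer face of $S$, seen on the sphere, also satisfies the Kasteleyn condition. Redraw $S$ so that a face at $b$ is the outer one. If the faces at $b$ are not top, Lemma \ref{lem:count} applies, with $\Gamma'$ a component of $\Gamma$. It gives $\odd(W)>|W|$. This is impossible because $S$ has a perfect matching.
\end{proof}

\begin{lem}\label{lem:apriori}
There is $C>0$ such that for all admissible $\Omega$ and all $R \geq C$,
\[
B(b,2R) \subset \Omega, \ \ a \in B(b,R) \quad \Rightarrow \quad |K_\Omega^{-1}(a,b)| \leq C^{1+|x(a)-x(b)|}.
\]
\end{lem}

\begin{proof}
1. We write $B_\rho$ for the balls around a given vertex. We claim that for every $s$ there is $r$ with the following property. Let $D \supset B_r$ be finite. Let $A,A' \subset B_s$ have sizes of the same parity, with $|A'| \leq 1$. If $D \setminus A$ has a perfect matching, then so does $D \setminus A'$.

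Suppose that $D \setminus A'$ has none. By Tutte's theorem \cite{LP}, there is $W \supset A'$ such that $D \setminus W$ has at least $|W|-|A'|+2$ odd components. Fix a large constant $\ell$ depending only on $G$. For $s+\ell<\rho<r-\ell$, set
\[
w(\rho) \de |W \cap B_\rho|, \qquad d(\rho) \de w(\rho+\ell)-w(\rho-\ell).
\]
We sort the odd components in three groups.
\begin{itemize}
\item At most $(1-c)w(\rho+\ell)$ lie in $B_\rho$, by \eqref{eq:T}.
\item At most $|W|-w(\rho-\ell)$ avoid $B_\rho$. Indeed, the matching of $D \setminus A$ joins each of them to $W \setminus B_{\rho-\ell}$.
\item At most $1+Cd(\rho)$ remain. Indeed, they all meet a fixed connected subgraph of $B_{\rho+\ell} \setminus B_{\rho-\ell}$, which $W$ cuts into at most $1+Cd(\rho)$ pieces.
\end{itemize}
Adding up, we get $c\, w(\rho+\ell) + 1-|A'| \leq Cd(\rho)$. Since $A' \subset W \cap B_s$, this forces $w(\rho+\ell) \geq 1$. It also forces $w$ to grow exponentially in $\rho$. For large $r$ this contradicts $w(\rho)=O(\rho^2)$, and the claim follows.

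2. Take a perfect matching of $\Omega \setminus \{a,b\}$. Apply Step 1 with $D$ a ball around $a$, together with the partners of its vertices. As long as $b$ is far from $a$, we take $A=\{a\}$ and $A'=\{a'\}$, where $a'$ is a bounded step closer to $b$. Once $a$ is near $b$, we take $A=\{a,b\}$ and $A'=\emptyset$.

Each operation changes the matching in a given region of bounded size. So it is boundedly many-to-one and changes weights by a bounded factor. We conclude with \eqref{eq:monomer}.
\end{proof}

\subsection{Negative solutions}
We must improve the exponential bound of Lemma \ref{lem:apriori} to a subexponential one. The possible obstructions are the following objects.

\begin{defi}
A \emph{negative solution} is a pair $(g,u) \neq (0,0)$, where $g$ is a real solution of $Kg=0$ on $G$, $u \geq 0$, and $-u$ is a stream function of $g$. Its size on a face $F$ is
\[
q(F) \de u(F) + \max_{a \in F} g(a)^2.
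\]
It has \emph{exponent} $\kappa \in \R^2$ if $q = O(e^{2\kappa\cdot x})$.
\end{defi}

By Lemma \ref{lem:max}, every negative solution has $u>0$ everywhere. A non-zero pointwise limit of negative solutions is a negative solution. If $\kappa \neq 0$ then $g \neq 0$.

When $\kappa \neq 0$, a divergence free current of size $O(e^{2\kappa\cdot x})$ has exactly one stream function of size $O(e^{2\kappa\cdot x})$. It is obtained by summing the current along rays in the direction $-\kappa$. We call it \textit{normalized}.

\begin{thm}\label{thm:3}
There is no negative solution with a non-zero exponent.
\end{thm}

We first treat the periodic case, where the Chern number enters again. In \S\ref{sec:3.4} we reduce the general case to it.

\subsection{Deforming a periodic negative solution}
Call a negative solution \textit{periodic} if it has an exponent $\kappa \neq 0$ and $ge^{-\kappa\cdot x}$ is periodic under a sublattice of finite index. Then so is $ue^{-2\kappa\cdot x}$.

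\begin{lem}\label{lem:periodic}
There is no periodic negative solution.
\end{lem}

\begin{proof}
Suppose that $(g,u)$ is one. We rename the sublattice $\Z^2$. This affects neither the gap nor the Chern number.

1. \textit{A path of weights.} For $T \geq 0$, set $g_T = ge^{(T-1)\kappa\cdot x}$. Let $e=ab$ be an edge between the faces $F$ and $F'$. Define
\begin{equation}\label{eq:path}
\nu_T(e) \de
\begin{cases}
\dfrac{|u(F)^T-u(F')^T|}{T\,|g_T(a)g_T(b)|} & \text{if } g(a)g(b) \neq 0,\\[3mm]
\nu(e)\, e^{(T-1)\kappa\cdot(x(a)-x(b))} & \text{if } g(a)=0, \ g(b) \neq 0,\\[1mm]
\nu(e) & \text{if } g(a)=g(b)=0.
\end{cases}
\end{equation}
These weights are periodic and positive, and $\nu_1=\nu$. They have a positive limit $\nu_0$ as $T \to 0$.

The function $g_T$ solves the equation for $\nu_T$. At the zeros of $g$ this follows from the second line of \eqref{eq:path}. Elsewhere it holds because the current derives from the stream function $-u^T/T$. Thus $\nu_T$ has a periodic negative solution with exponent $T\kappa$, for every $T>0$.

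2. \textit{The gap stays open for $T>0$.} Otherwise, Lemma \ref{lem:dirac} applies to some $\nu_T$ with $T>0$. Since $J$ is onto, this weight has a real $2\Z^2$-periodic solution $f$ with stream function $\kappa\cdot x+O(1)$. Then $g_T+f$ has the stream function
\[
-u^T/T + O(e^{T\kappa\cdot x}) + \kappa\cdot x + O(1).
\]
It tends to $-\infty$ as $\kappa\cdot x \to \pm\infty$. So its supremum is finite, and is approached with $\kappa\cdot x$ bounded. Translating along a maximizing sequence, we get a solution $\lambda g_T+f$, $\lambda>0$, whose stream function attains its supremum. This contradicts Lemma \ref{lem:max}. Hence $c_1(\nu_T)=c_1(\nu)$ for all $T>0$.

3. \textit{The Dirac point at $T=0$.} The weight $\nu_0$ has the periodic solution $g_0$. By Lemma \ref{lem:dirac}, the Hessian of $P(e^{i\xi})$ at $\xi=0$ is non-degenerate for this weight. For every weight, $P(e^{i\xi})$ is even in $\xi$. Therefore, for small $T>0$,
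\begin{equation}\label{eq:smooth}
P = 0 \quad \text{and} \quad \nabla_z P \neq 0 \qquad \text{at the weight } \nu_T \text{ and the multiplier } z = e^{T\kappa}.
\end{equation}

We claim that $P$ is irreducible in $\C[\nu,z^{\pm1}]$, where the weights are now indeterminates. First consider $p=\Pf K(0)$. It involves every edge, and it is homogeneous of degree one in the edges at each vertex. In a factorization, all edges at a given vertex must then belong to the same factor. Since $G$ is connected, $p$ is irreducible.

Now let $P=QQ'$. Both factors are homogeneous in the edges at each vertex, and $P=p^2$ at $z=(1,1)$. Hence $Q$ has the same degree $0$, $1$ or $2$ at all vertices. For each perfect matching $M$, the coefficient of $\nu(M)^2$ in $P$ is $1$. So a factor of degree $0$ is a unit.

If both degrees are $1$, the same observation shows that the coefficients of $\nu(M)$ in $Q$ and $Q'$ are inverse monomials in $z$. Up to a constant, we get $Q=\sum_M \pm z^{n(M)}\nu(M)$ and $Q'(z)=Q(1/z)$. Then at $\nu_0$,
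\[
P(e^{i\xi}) = |Q(e^{i\xi})|^2 = (v\cdot\xi)^2+O(|\xi|^3) \quad \text{for some } v \in \R^2.
\]
This Hessian is degenerate, a contradiction. The claim follows.

4. \textit{Removing the zeros of $g$.} Near the point \eqref{eq:smooth}, the real zeros $(\nu,z)$ of $P$ form a smooth hypersurface $\Sigma$. Along $\Sigma$ the kernel is one-dimensional and varies continuously. So does the normalized stream function. Hence all points of $\Sigma$ close to \eqref{eq:smooth} give periodic negative solutions, for gapped weights with Chern number $c_1(\nu)$.

Fix a vertex $a$. Row $a$ of the adjugate of the Bloch matrix contains a non-zero polynomial. Its degree in $\nu$ is less than that of $P$. By irreducibility, it does not vanish on any open subset of $\Sigma$. Where it is non-zero, the kernel element does not vanish at $a$. After changing $\nu$, we may therefore assume that $g$ vanishes nowhere.

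Reverse edges so that $g>0$, and set $y=\log u$. Then $y$ is strictly larger on the right of each edge than on its left. The first line of \eqref{eq:path} now defines all weights in terms of $y$, $\kappa$ and the periodic function $ge^{-\kappa\cdot x}$.

Perturb $\kappa$ and the periodic part of $y$ slightly, which keeps the gap open. We can arrange that $\kappa\cdot n=0$ for a primitive vector $n$, and that $y$ is one-to-one on the faces of the cylinder $G/\Z n$. Steps 1 and 2 apply to these new data.

5. \textit{The limit $T\to\infty$.} Let $y_e$ be the value of $y$ on the right of $e$. Then
\begin{equation}\label{eq:trop}
\lim_{T\to\infty} \frac{\log \nu_T(M)}{T} = \sum_{e=ab \in M} \big(y_e - \kappa\cdot x(a) - \kappa\cdot x(b)\big)
\end{equation}
for each perfect matching $M$ of $G/\Z^2$. We show below that exactly one $M$ maximizes \eqref{eq:trop}. Its sector is then dominant for large $T$. By Step 2 and Lemma \ref{lem:dominant}, $c_1(\nu)=0$, which is the desired contradiction. The argument uses nested odd sets, like the blossom algorithm of Edmonds \cite{Ed}.

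6. \textit{Nested odd sets.} Work on the cylinder. Let $G_t$ be the spanning subgraph formed by the edges with $y_e \geq t$. It has one infinite component $I_t$, and finitely many other components that are not single vertices.

As $t$ decreases through $y(F)$, the edges added are the clockwise edges of $F$. Their number $k$ is odd. The other edges of $F$ are already present. So the new edges join $k$ components in a cycle.

These $k$ components are distinct. Otherwise, a simple closed curve running through $F$ and one component would separate two clockwise edges of $F$. But every face has a clockwise edge, across which $y$ decreases. Starting across each of the two edges, we could therefore descend to the end $y \to -\infty$ of the cylinder without meeting the curve. This is absurd.

Call a perfect matching $M$ of the cylinder \textit{tight} if for every $t$, $M \cap G_t$ covers $I_t$, and all vertices but one of each finite component of $G_t$. An odd cycle minus one vertex has exactly one perfect matching. By induction over the mergers, each finite component therefore has odd size. Moreover, the choice of its uncovered vertex determines exactly one tight way to match the rest.

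When a merger involves the infinite component, the other $k-1$ components must be paired along the cycle. This fixes their uncovered vertices. Every vertex $a$ joins the infinite component at a finite level $t(a)$. Hence there is exactly one tight matching. By uniqueness it is $\Z^2$-periodic.

7. \textit{The maximizer.} The function $t(a)-2\kappa\cdot x(a)$ is periodic. Up to a constant independent of $M$, \eqref{eq:trop} thus equals $\sum_{ab \in M} \big(y_{ab}-\frac12t(a)-\frac12t(b)\big)$. Write each term as an integral of indicator functions and lift $M$ to the cylinder. The sum becomes the integral, over one period in $t$, of
\begin{gather*}
\#\{\text{edges of } M \cap G_t \text{ in finite components of } G_t\} \\
- \tfrac12\, \#\{\text{vertices of } I_t \text{ not covered by } M \cap G_t\}.
\end{gather*}
This is at most $\sum_Y (|Y|-1)/2$, where $Y$ runs over the finite components of $G_t$. Equality holds for all $t$ exactly when $M$ is tight. So the maximizer is unique.
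\end{proof}

\subsection{Proof of Theorem \ref{thm:3}}\label{sec:3.4}
Assume that some negative solution has a non-zero exponent. We construct a periodic one, against Lemma \ref{lem:periodic}.

1. \textit{Quasi-periodic solutions.} Let $(g,u)$ have exponent $\kappa \neq 0$. We call it quasi-periodic along $n \in \Z^2$ if the sequences $j \mapsto e^{-j\kappa\cdot n}g(a+jn)$ are trigonometric sums, with frequencies in a finite set independent of $a$. No limit of these rescaled translates of $g$ vanishes identically. Since $u>0$ for every negative solution, compactness gives
\begin{equation}\label{eq:lower}
\inf_{j \in \Z} e^{-2j\kappa\cdot n}u(F+jn)>0 \quad \text{for every face } F.
\end{equation}
In the same way, quasi-periodicity along both basis vectors gives $u \geq ce^{2\kappa\cdot x}$.

2. \textit{Binomial factors.} Suppose that $P$ has a factor $z^n-\zeta$, with $n$ primitive and $|\zeta|=e^{\kappa\cdot n}$. We claim that no negative solution with exponent $\kappa$ is quasi-periodic along $n$.

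By \eqref{eq:gap}, $\kappa\cdot n \neq 0$. On $\{z^n=\zeta\}$, the Bloch matrix has a kernel vector that is polynomial in the remaining variable. Taking a real or imaginary part, we get a real solution $f \neq 0$ supported in a strip parallel to $n$, with $f=O(e^{\kappa\cdot x})$. Its normalized stream function vanishes outside a wider strip. By Lemma \ref{lem:max}, it is positive somewhere.

Let $(g,u)$ contradict the claim. The normalized stream function $h_t$ of $g+tf$ equals $-u$ outside the strip. Consider the supremum of $h_te^{-2\kappa\cdot x}$ over the strip. It is continuous in $t$, negative at $t=0$ by \eqref{eq:lower}, and positive for large $t$. Choose $t$ where it vanishes, and translate along $n$ following a maximizing sequence. The limit has a non-constant stream function that attains its supremum $0$. This contradicts Lemma \ref{lem:max}.

3. \textit{Exceptional exponents.} Let $Q$ be an irreducible factor of $P$ with infinitely many zeros on the torus $|z_j|=e^{\kappa_j}$, $j=1,2$. By B\'ezout's theorem, $Q(z)$ and $\overline{Q}(e^{2\kappa}/z)$ agree up to a unit. If this happens for two values $\kappa \neq \kappa'$, the exponents of $Q$ lie on a line orthogonal to $\kappa-\kappa'$. Then $Q$ is a binomial $z^n-\zeta$, up to a unit.

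Hence there is a finite set of \textit{exceptional} $\kappa$, outside which the zeros of $P$ on this torus consist of finitely many points, and possibly of circles $z^n=\zeta$ that all have the same $n$.

Let $(g,u)$ have a non-zero, non-exceptional exponent $\kappa$. The Fourier transform of the bounded function $ge^{-\kappa\cdot x}$ is a distribution of finite order, supported on these zeros. If $z^n$ takes finitely many values on them, a polynomial in $z^n$ annihilates this distribution. Bounded solutions of a linear recurrence are trigonometric sums, so $g$ is then quasi-periodic along $n$.

By Step 2, there are therefore no circles. Thus $g$ is quasi-periodic in every direction, and $u \geq ce^{2\kappa\cdot x}$.

4. \textit{A two-sided bound.} We claim that some negative solution satisfies
\begin{equation}\label{eq:R}
q(F') \leq Cu(F)\, e^{2\kappa\cdot(x'-x)+2\epsi|x'-x|}, \qquad x=x(F), \ \ x'=x(F'),
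\end{equation}
for all faces $F,F'$, with $0 \leq \epsi<|\kappa|$. By Step 3, it is enough to find one with a non-zero, non-exceptional exponent.

Start from a negative solution with exponent $\kappa \neq 0$. Choose $\epsi \in (0,|\kappa|)$ so that no exceptional point is at distance $\epsi$ from $\kappa$. The function $v=qe^{-2\kappa\cdot x}$ is bounded. If \eqref{eq:R} fails, there are faces $F_j$, with labels $x_j$, such that
\[
u(F_j)e^{-2\kappa\cdot x_j} = o\Big(\max_{F'} v(F')e^{-2\epsi|x'-x_j|}\Big).
\]
Let $F_j'$, with label $x_j'$, attain the maximum. Then for all $F$,
\[
v(F) \leq v(F'_j)\, e^{2\epsi(|x-x_j|-|x_j'-x_j|)}.
\]
Translate by $x'_j$, rescale so that $q(F'_j)=1$, and pass to a limit.

If $x_j'-x_j$ had a bounded subsequence, the limit would be a negative solution with $u=0$ on some face. So $|x_j'-x_j| \to \infty$. The limit then has exponent $\kappa+\epsi\omega$ for some unit vector $\omega$. This exponent is non-zero and non-exceptional, and the claim follows.

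5. \textit{Sliding.} Let $(g,u)$ satisfy \eqref{eq:R}. For a solution $f$, set $\|f\|^2=\sup_{a \in F}|f(a)|^2/u(F)$, the supremum running over all faces. Since $\epsi<|\kappa|$, $u$ decays geometrically along rays in the direction $-\kappa$. Summing along these rays, each real $f$ with $\|f\|<\infty$ gets a stream function $h_f$ with $|h_f| \leq C\|f\|^2u$. Set
\[
\sigma(f) \de \sup_F \frac{h_f(F)}{u(F)}.
\]
This is continuous in $f$, and $\sigma(g)=-1$. If $\sigma(f)=0$, translate along a maximizing sequence $F_j$ and apply Lemma \ref{lem:max} to the limit. Along a subsequence, we obtain
\begin{equation}\label{eq:vanish}
u(F_j)^{-1/2} f\big(\cdot+x(F_j)\big) \to 0 \quad \text{pointwise}.
\end{equation}

Consider the negative solutions that satisfy \eqref{eq:R} with given constants, and that have $u=1$ on a reference face. They form a compact set, on which $\Z^2$ acts by translation and rescaling. Choose $(g,u)$ in a minimal closed invariant subset. Let $X$ be the real span of the translates of $g$.

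Suppose that $f=\sum c_n g(\cdot+n) \in X$ has $\sigma(f)=0$. By \eqref{eq:vanish}, the same combination of translations annihilates a point of the minimal set. So it annihilates all of them, and $f=0$. Therefore $\sigma$ does not vanish on $X \setminus \{0\}$. Joining $f$ to $g$ or $-g$ by a segment, we see that $\sigma<0$ on $X \setminus \{0\}$.

6. \textit{A Bloch wave.} By \eqref{eq:R}, translations are bounded and invertible on the complexification of $X$. Commuting bounded operators on a non-zero complex normed space have a joint approximate eigenvalue \cite{SZ}. So there are $z \in (\C^*)^2$ and $f_j$ with $\|f_j\|=1$ and $\|f_j(\cdot+n)-z^nf_j\| \to 0$ for each $n$.

Translate to a face where $\max|f_j|^2 \geq u/2$, rescale, and pass to a limit. We get a solution $\psi \neq 0$ with multiplier $z$. By Step 5, $\re\psi$ and $\im\psi$ have non-positive stream functions. These, and $\psi$ itself, decay in the direction $-\kappa$. Hence $\kappa'=(\log|z_1|,\log|z_2|)$ is non-zero, and $\re\psi$ or $\im\psi$ gives a negative solution with exponent $\kappa'$.

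7. \textit{Rational phases.} If the arguments of $z_1$ and $z_2$ lie in $\pi\mathbb{Q}$, this solution is periodic and we are done. Otherwise $z$ is not real. Apply the first part of Step 5, with this quasi-periodic solution as reference.

For every solution $\varphi \neq 0$ with multiplier $z$, $\re\varphi$ is non-zero and quasi-periodic. So \eqref{eq:vanish} cannot hold, and $\sigma(\re\varphi) \neq 0$. By connectedness, $\sigma(\re\varphi)<0$ for all such $\varphi$.

As in Lemma \ref{lem:dirac}, the normalized stream function of $\re(e^{i\theta}\varphi)$ has the form $A+\re(e^{2i\theta}B)$. We have just shown that $A+|B|<0$. It suffices to check this inequality on the faces of one cell, and it depends continuously on $\varphi$ and on the multiplier. By compactness of the unit sphere, it holds for all non-zero solutions whose multiplier is a zero of $P$ close to $z$.

By Step 2, the components of $\{P=0\}$ through $z$ are not binomial. On such a component, the holomorphic function $d\log z_2/d\log z_1$ is real on no open set. Wherever it is not real, the two arguments are local coordinates. So points with arguments in $\pi\mathbb{Q}$ accumulate at $z$. Any one of them close enough to $z$ gives a periodic negative solution. \qed

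\subsection{Proof of Theorem \ref{thm:2}}
1. Assume that $x(b)=0$, and set $r=R/3$ and $f=K_\Omega^{-1}(\cdot,b)$. Let $-u$ be the stream function of $f$ that vanishes around $b$. By Lemma \ref{lem:finite}, $u \geq 0$. Define $q(F)=u(F)+\max_{a \in F}f(a)^2$. By Lemma \ref{lem:apriori}, there is $L>0$ such that $q \leq e^{L(1+|x|)}$ for $|x| \leq r$. We claim that, uniformly in $\Omega$,
\begin{equation}\label{eq:subexp}
\max_{|x| \leq r} \Big(\log q - \frac{4L|x|^2}{r}\Big) \leq o(r).
\end{equation}

Otherwise the maximum exceeds $\epsi r$ along a sequence of domains with $r \to \infty$. By the bound on $q$, it is attained at a face $F_r$ whose label satisfies $\epsi r/2L \leq |x_r| \leq r/2$. For faces with label $x_r+n$,
\[
q \leq q(F_r) \exp\Big(\frac{8L\, x_r\cdot n+4L|n|^2}{r}\Big).
\]
Translate by $x_r$, rescale so that $q(F_r)=1$, and pass to a limit. Both $b$ and the boundary of $\Omega$ go to infinity. We obtain a negative solution with exponent $\lim 4Lx_r/r \neq 0$. This contradicts Theorem \ref{thm:3} and proves \eqref{eq:subexp}.

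2. By \eqref{eq:gap}, $K(\xi)^{-1}$ is analytic. Hence $|K^{-1}(a,a')| \leq Ce^{-\gamma_1|x(a)-x(a')|}$ for some $\gamma_1>0$. Let $\chi$ be the indicator function of $B(b,tr)$, with $0<t<1/2$. Then
\[
\chi f - K^{-1}(\cdot,b) = K^{-1}[K,\chi]f.
\]
The function $[K,\chi]f$ is supported on $O(r)$ vertices with $|x|=tr+O(1)$. By \eqref{eq:subexp}, for $a \in B(b,tr/2)$,
\[
\big|f(a)-K^{-1}(a,b)\big| \leq \exp\Big(-\frac{\gamma_1tr}{2}+2Lt^2r+o(r)\Big).
\]
Fixing $t<\gamma_1/8L$ gives \eqref{eq:main}.

3. By \eqref{eq:main} and \S\ref{sec:3.1}, $\mu_\Omega(e_1,\dots,e_k \in M)$ converges to the right-hand side of \eqref{eq:local} as $R \to \infty$. The convergence is uniform over admissible sets $\Omega \supset B(b,R)$. For any Gibbs measure, the probability of this event is an average of such quantities. So every Gibbs measure satisfies \eqref{eq:local}, and these probabilities determine it. A Gibbs measure exists: take a weak limit of $\mu_\Omega$ along admissible sets that exhaust $V$. \qed

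\subsection{Proof of Corollary \ref{cor:1}}
Take $V=\Z^2$, with edges in the directions $v_1=(1,0)$, $v_2=(0,1)$ and $v_3=(1,1)$. We use the $2 \times 2$ cell, for which every edge lies in a periodic matching. Write $K=\sum_j w_j(S_j-S_j^{-1})$, where $S_j$ is the shift by $v_j$, signed according to the orientation.

By \eqref{eq:parity}, the $S_j$ anticommute and $S_3=S_1S_2$. Hence $S_j^2$ is the translation by $2v_j$, up to a constant sign, and
\[
-K^2=\sum_{j=1}^3 w_j^2\big(2-S_j^2-S_j^{-2}\big), \qquad S_3^2=-S_1^2S_2^2.
\]
At each momentum, the $S_j^2$ are scalars of modulus one, and they cannot all equal $1$. So the weight is gapped.

The four numbers $|p_\alpha|$ are $4w_1^2$, $4w_2^2$, $4w_3^2$ and $4\sum_j w_j^2$. On the other hand, $Z=4\sum_j w_j^2$ and $\sum_\alpha p_\alpha=2Z$. Thus every $p_\alpha$ is positive, and $|c_1(\nu)|=1$ by Theorem \ref{thm:1}. The gap and the Chern number are stable under small periodic perturbations, so Theorem \ref{thm:2} applies. \qed

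\end{document}
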